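\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\LL{\mathbb{L}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Analytic invariant foliations and failure of rigidity for Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
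\maketitle

\begin{abstract}
For every sufficiently large $d$ we construct a real-analytic Anosov diffeomorphism of $\TT^d$ whose stable and unstable foliations are both real-analytic, and which is not $C^1$ conjugate to any affine automorphism of an infranilmanifold. This disproves the conjecture, going back to Flaminio and Katok, that $C^\infty$ invariant foliations force a smooth conjugacy to an algebraic model.

The diffeomorphism can be chosen to preserve Lebesgue measure. Hence the invariant connection or symplectic form in the classification theorem of Benoist and Labourie cannot be replaced by an invariant volume. It can also be chosen dissipative, and then it is not even bi-Lipschitz conjugate to an algebraic model.
\end{abstract}

\section{Introduction}

This paper is about the question of whether smoothness of the invariant foliations characterizes algebraic Anosov diffeomorphisms. The stable and unstable subbundles of an Anosov diffeomorphism are in general only H\"older continuous. For a hyperbolic affine automorphism of an infranilmanifold they are smooth, and they remain so after a smooth change of coordinates. The converse is a well-known problem in smooth rigidity.

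\begin{conjecture*}
A $C^\infty$ Anosov diffeomorphism of a closed manifold with $C^\infty$ stable and unstable foliations is $C^\infty$ conjugate to an affine automorphism of an infranilmanifold.
\end{conjecture*}

The subject began with the work of Avez~\cite{Av} on $\TT^2$. Flaminio and Katok~\cite{FK} formulated the conjecture, in a stronger form which only asks for $C^2$ foliations, and proved it for symplectic diffeomorphisms of $\TT^4$ with $C^\infty$ foliations. In dimension two, sharp results are due to Hurder and Katok~\cite{HK} and to Ghys~\cite{Gh}. De la Llave~\cite{dlL} showed that the version with finitely smooth foliations is too strong: for each $k$ he found examples which are $C^k$ but not $C^{k+1}$ conjugate to a toral automorphism. These examples leave the above conjecture open.

The main general result is due to Benoist and Labourie~\cite{BL}, following their work with Foulon on contact flows~\cite{BFL}. They proved the conjecture for transitive diffeomorphisms which preserve a smooth connection or a smooth symplectic form. Without such a structure the problem has been open even on tori, where a topological conjugacy is available by Franks and Manning~\cite{Fr,Mn}. More recently, Gu~\cite{Gu} proved that a $C^{2+}$ stable foliation of codimension one forces rigidity of the unstable exponent. Kalinin and Sadovskaya~\cite{KS} obtained rigidity from regularity of weak stable foliations near an automorphism. Zhang~\cite[Theorem 1.2]{Z} proved the analogue of the conjecture for holomorphic diffeomorphisms with holomorphic subbundles, on manifolds homeomorphic to tori.

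Here we show that the conjecture is false. It fails on the standard torus, in the real-analytic category, and for volume preserving diffeomorphisms of codimension one.

\subsection{The setting and the main result}

Let $\TT^d=\RR^d/(2\pi\ZZ)^d$ and let $A\in{\rm GL}(d,\ZZ)$ be given by
$$
A(x_0,x_1,\dots,x_{d-1})=(x_1,\dots,x_{d-1},\,7x_1-x_0).
$$
Its characteristic polynomial is $P(z)=z^d-7z+1$. The automorphism $A$ is hyperbolic and irreducible, and it has exactly one stable eigenvalue $\mu$, which is close to $1/7$ (Lemma~\ref{lem:roots}). Denote by $\omega=(1,\mu,\dots,\mu^{d-1})$ the stable eigenvector and by $L^u$ the unstable hyperplane.

\begin{theorem}\label{thm:main}
For every sufficiently large $d$ there is a real-analytic Anosov diffeomorphism $f\colon\TT^d\to\TT^d$, homotopic to $A$, with the following properties.
\begin{enumerate}
\item The unstable subbundle of $f$ is the constant subbundle $L^u$. The stable subbundle is spanned by a real-analytic vector field $X$ such that $Df\cdot X=\mu\,X\circ f$.
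\item We have $f(0)=0$ and $\tr Df(0)\neq\tr A$. In particular, $f$ is not $C^1$ conjugate to any affine automorphism of an infranilmanifold.
\end{enumerate}
Moreover, $f$ can be chosen to have either one of the following additional properties.
\begin{itemize}
\item[{\rm(I)}] $|\det Df(0)|<1$, and $f$ is not bi-Lipschitz conjugate to any volume preserving diffeomorphism.
\item[{\rm(II)}] $f$ preserves Lebesgue measure.
\end{itemize}
\end{theorem}

\begin{remark}
Anosov diffeomorphisms of tori are transitive. So by~\cite{BL} these examples preserve no smooth connection and no smooth symplectic form. Property (II) shows that a volume form is not a substitute for these structures.
\end{remark}

\begin{remark}
The proof is perturbative, and the small parameter is supplied by the dimension. We do not try to optimize the threshold for $d$, and we prove nothing about small dimensions such as $d=3$. For a given $d$ the size of the perturbation is dictated by the construction and cannot be sent to zero. The topological classification problem is not affected, since $f$ is topologically conjugate to $A$.
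\end{remark}

\subsection{Stable holonomy and the solvable action}

Following Gogolev and Shi~\cite[Section 6.1]{GS}, one can encode an invariant foliation by an action of the solvable group $\Gamma=\ZZ\ltimes_A\ZZ^d$ on a transverse leaf. Let $F$ be the lift of $f$ which fixes the origin and let $\tilde\cF^s$ be the lifted stable foliation. Then $\Gamma$ acts on $L^u\subset\RR^d$ by
\begin{equation}\label{eq:action}
(m,n)\cdot x=\tilde\cF^s\big(F^m(x)+2\pi n\big)\cap L^u .
\end{equation}
For $f=A$ this action is affine.

\begin{corollary}\label{cor:action}
Let $f$ and $X$ be as constructed in the proof of Theorem~\ref{thm:main}.
\begin{enumerate}
\item The action \eqref{eq:action} is real-analytic. It is topologically conjugate, but not $C^1$ conjugate, to the affine action.
\item For a suitable $t$, the time-$t$ map of $X$ is a real-analytic diffeomorphism of $\TT^d$ which is topologically conjugate, but not $C^1$ conjugate, to a Diophantine translation.
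\end{enumerate}
\end{corollary}

The second item is a by-product. It shows that real-analyticity is not enough for a positive answer to~\cite[Question 1]{FaK}.

\subsection{The mechanism}

Our construction shares one feature with the rigidity theorems of Gogolev and Shi~\cite{GS}: the holonomy of an invariant foliation is self-similar. A long Diophantine near-return of a leaf is brought to unit scale by iterating $f$, and every linear relation among the vectors $A^jn$ has to be obeyed by the nonlinear holonomy maps. In their setting these constraints force the center Lyapunov exponents to be those of $A$. We treat the self-similarity as an equation to be solved, namely $f_*X=\mu X$, and we choose $A$ so that one short relation, $A^d=7A-I$, links two very distant scales.

Here is an informal description of why a nonlinear solution exists. Fix an index $J$ much smaller than $d$. The function $\cos(7x_{J+1}-x_J)$ is the pull-back of $\cos x_J$ by $A^d$, so it oscillates about $7^d$ times more slowly along $\omega$. It is also produced, at order eight, by the nonlinear interaction of $\cos x_J$ and $\cos x_{J+1}$. A perturbation of amplitude $t$ therefore reproduces itself when $t\approx ct^8$, with $c$ roughly equal to $7^d$. The non-zero root is of size about $7^{-d/7}$. The work consists in showing that $c\ne0$ and that all other interactions are negligible.

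The analytic framework is the renormalization scheme of Koch~\cite{K1}, adapted to flows on tori by Lopes Dias~\cite{LD}. From there we take the splitting into resonant and non-resonant Fourier modes, and the gain of analyticity on the resonant ones. Self-reproducing resonances appear in the approximate renormalization of Escande and Doveil~\cite{ED}, and Koch~\cite{K2} gave a computer-assisted construction of a non-trivial fixed point for Hamiltonians with two degrees of freedom. The flexibility theorem of Berger, Gourmelon and Helfter~\cite{BGH} suggested looking for such a fixed point among flows on tori. The ingredients specific to this paper are the large dimension regime and the weight which isolates a single resonance. Apart from the Franks--Manning theorem, which is used for Corollary~\ref{cor:action}, the proofs do not rely on the results quoted above.

\section{Preliminaries}\label{sec:preli}

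Throughout the paper $d$ is sufficiently large. The letter $C$ denotes positive constants independent of $d$, and $O(\cdot)$, $o(\cdot)$ refer to $d\to\infty$.

\subsection{The linear model}

\begin{lemma}\label{lem:roots}
The polynomial $P$ is irreducible over $\QQ$. It has exactly one root $\mu$ in the closed unit disk, and $1/7<\mu<1/6$, $\mu^{-1}=7-\mu^{d-1}$. Every other root $\nu$ satisfies $6<|\nu|^{d-1}<8$, and hence $1+1/d<|\nu|<1+3/d$. There is a real root $\nu>1$, and there is a root with $\im\nu<-1/2$.
\end{lemma}

\begin{proof}
On the unit circle $|7z|>|z^d+1|$. By Rouch\'e's theorem there is exactly one root in the closed disk, and it is located by $P(1/7)>0>P(1/6)$. A non-constant monic integer factor of $P$ has constant term $\pm1$, so it must vanish at $\mu$. Hence $P$ is irreducible. The other roots satisfy $\nu^{d-1}=7-\nu^{-1}$, which gives the bounds. Since $P(1)<0$, one of them is real and larger than $1$. The squares of all the roots sum to zero, so some root has $\re\nu^2<0$. Then $|\im\nu|>1/2$, and we take either $\nu$ or $\bar\nu$.
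\end{proof}

The eigenvector of a root $\nu$ is $\omega_\nu=(1,\nu,\dots,\nu^{d-1})$. We will perturb $A$ only along an invariant subspace $V\subset L^u$. There are two choices, which lead to properties (I) and (II), and we treat them together.

\medskip
\noindent{\bf Case I.} The root $\nu>1$ is real and $V=\RR\omega_\nu$. We give $V$ the inner product for which $\omega_\nu$ is a unit vector.

\noindent{\bf Case II.} The root $\nu$ has $\im\nu<-1/2$ and $V$ is spanned by $\re\omega_\nu$, $\im\omega_\nu$. We declare this basis to be orthonormal and positively oriented, and write $y^\perp$ for the rotation of $y\in V$ by $\pi/2$.
\medskip

Let $\rho=|\nu|$ and $\kappa=\rho/\mu$. Then $A|_V$ is $\rho$ times an orientation preserving isometry, and
$$
\kappa=7+O(1/d),\qquad 7^d\le\kappa^d\le C\,7^d .
$$

We identify a frequency $k\in\ZZ^d$ with the element $k_0+k_1z+\dots+k_{d-1}z^{d-1}$ of the ring $\ZZ[z]/(P)$. The characters $e_k(x)=\exp(ik\cdot x)$ then satisfy $e_k\circ A=e_{zk}$. Note that
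$$
z^d=7z-1,\qquad z^{-1}=7-z^{d-1}.
$$
Let $\delta(k)=k\cdot\omega=k(\mu)$, and define $\xi(k)\in V$ by $k\cdot y=\langle\xi(k),y\rangle$ for all $y\in V$. The vector $\xi(k)$ has coordinate $k(\nu)$ in Case I and coordinates $(\re k(\nu),\im k(\nu))$ in Case II. By irreducibility, $\delta(k)$ and $\xi(k)$ vanish only for $k=0$.

In Case I put $n_j=\omega_\nu$ and $\gamma=\nu$. In Case II put $n_j=\rho^{-j}\xi(z^j)^\perp$ and $\gamma=\im\nu$. In both cases the $n_j$ are unit vectors, $|\gamma|>1/2$, and
\begin{equation}\label{eq:n}
\langle\xi(zk),y\rangle=\langle\xi(k),Ay\rangle,\qquad An_j=\rho\,n_{j-1},\qquad \langle\xi(z^{j+1}),n_j\rangle=\gamma\rho^j .
\end{equation}
Write $|k|=\sum_{j\ge0}|k_j|$ and $|k|_*=\sum_{j\ge1}|k_j|$. Since $\rho^{d-1}<8$, we have
\begin{equation}\label{eq:k0}
|k_0|\le|\delta(k)|+\sum_{j\ge1}\mu^j|k_j|,\qquad |\xi(k)|\le|\delta(k)|+9|k|_* .
\end{equation}

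\subsection{Resonant frequencies and the weight}

Let $J$ be the smallest integer with $\mu^J\le d^{-2}$, so that $J=O(\log d)$. We call $k$ \emph{resonant}, and write $k\in\cR$, if
$$
k_0=k_1=\dots=k_J=0\qquad\text{or}\qquad|\delta(k)|\le\mu^{J+3}|k|_* .
$$
The frequencies $\pm z^j$ with $J<j<d$ are called \emph{principal}.

\begin{lemma}\label{lem:res}
The following statements hold.
\begin{enumerate}
\item If $k\in\cR$, then $|\delta(k)|\le\mu^{J+1}|k|_*$ and $|\xi(k)|\le10|k|_*$.
\item If $k\notin\cR$, then $1+|\xi(k)|\le Cd^2|\delta(k)|$.
\item We have $z^j\in\cR$ for all $j>J$. If $k\in\cR$ is neither zero nor principal, then $|k|_*\ge2$.
\item If $|k|\le7$, $k_0=\dots=k_{J-1}=0$ and $k_J\ne0$, then $k\notin\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two items follow from the definition and \eqref{eq:k0}. For the second, note that if $k\ne0$ and $|k|_*=0$, then $\delta(k)$ is a non-zero integer.

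Principal frequencies are resonant by definition. If $j\ge d$, then $\delta(z^j)=\mu^j\le\mu^{J+3}$ is not an integer, so $|z^j|_*\ge1$ and $z^j\in\cR$. Let $k\in\cR$. If $|k|_*=0$, then $\delta(k)=0$ and $k=0$. If $|k|_*=1$, then $k=k_0\pm z^j$ with $1\le j<d$ and $|k_0\pm\mu^j|\le\mu^{J+1}$. This forces $k_0=0$ and $j>J$.

In the last item $|\delta(k)|\ge\mu^J(1-6\mu)>7\mu^{J+3}$, because $\mu\to1/7$.
\end{proof}

Define the weight
$$
\ell(k)=\sum_{j=1}^{d-1}a_j|k_j|+2d\,|\delta(k)|,\qquad\text{where}\quad a_j=j+\frac d5\,(1-\mu^j).
$$
It is the restriction of a norm on $\RR^d$. The sequence $a_j$ is increasing, with $a_0=0$, $a_1\ge6d/35$ and $7a_2\ge48d/35$. In particular,
\begin{equation}\label{eq:ell}
\ell(k)\ge\frac{6d}{35}\quad(k\ne0),\qquad\qquad j+\frac d5\le\ell(z^j)\le j+\frac d5+\frac2d\quad(J<j<d).
\end{equation}
The next two lemmas are the reason for this choice of weight.

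\begin{lemma}\label{lem:shift}
If $k\in\cR$, then $\ell(z^{-1}k)\le\ell(k)-0.99\,|k|_*$. If, in addition, $k$ is neither zero nor principal, then $\kappa\,e^{\ell(z^{-1}k)}\le0.98\,e^{\ell(k)}$. In particular, the sequence $\kappa^je^{-\ell(z^j)}$ is decreasing for $j\ge d-1$.
\end{lemma}

\begin{proof}
The coordinates of $z^{-1}k$ with indices $1,\dots,d-1$ are $k_2,\dots,k_{d-1},-k_0$. Since $\frac d5(\mu^{-1}-1)=\frac d5(6-\mu^{d-1})=a_{d-1}+1$, we have
$$
a_j-a_{j-1}-1=\frac d5(\mu^{-1}-1)\mu^j\ge a_{d-1}\mu^j .
$$
Together with \eqref{eq:k0} this gives
$$
\ell(z^{-1}k)=\sum_{j\ge1}a_{j-1}|k_j|+a_{d-1}|k_0|+2d\mu^{-1}|\delta(k)|\le\sum_{j\ge1}(a_j-1)|k_j|+16d\,|\delta(k)| .
$$
The first assertion follows because $|\delta(k)|\le d^{-2}|k|_*$. The second follows from $|k|_*\ge2$ and $7e^{-1.98}<0.97$. It applies to $z^j$ for $j\ge d$, which is not principal because $\delta(z^j)=\mu^j$.
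\end{proof}

\begin{lemma}\label{lem:excess}
Let $M=7^de^{-54d/35}$. If $j>J$ and $z^j=k+k'$ with $k,k'\neq0$, then
$$
\kappa^j\le CM\,e^{\ell(k)+\ell(k')} .
$$
\end{lemma}

\begin{proof}
We have $\ell(z^{d+1})\ge7a_2+a_1\ge54d/35$. So for $j\ge d+1$ the assertion follows from the triangle inequality and the monotonicity in Lemma~\ref{lem:shift}.

Let $J<j\le d$. Then $z^j$ has exactly one non-zero coordinate of positive index. Denote this index by $l$ and the coordinate by $m$, so that $(l,m)=(j,1)$ for $j<d$ and $(l,m)=(1,7)$ for $j=d$. We will show that
\begin{equation}\label{eq:excess}
\ell(k)+\ell(k')\ge ma_l+2a_1 .
\end{equation}
If $k_l\notin[0,m]$, or if $k$ has a non-zero coordinate of positive index other than $l$, then the terms $a_n(|k_n|+|k_n'|)$ already give \eqref{eq:excess}. Otherwise $k=k_0+qz^l$ with $0\le q\le m$, and $k'$ has the same form. Recall that $k\ne0,z^j$. For $j<d$ this implies $k_0\ne0$. For $j=d$ it implies $7k_0+q\ne0$, while $\delta(k)=(7k_0+q)/7+O(\mu^d)$. In both cases $|\delta(k)|\ge1/8$, and likewise $|\delta(k')|\ge1/8$. Hence the left side of \eqref{eq:excess} is at least $ma_l+d/2>ma_l+2a_1$.

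The right side of \eqref{eq:excess} is at least $54d/35-(d-j)-1$, both for $j=d$ and for $j<d$. Since $\kappa^j\le\kappa^de^{-(d-j)}$, the lemma follows.
\end{proof}

\subsection{Function spaces}

For a Fourier series $g=\sum_k\hat g(k)e_k$ let
$$
\|g\|=\sum_k|\hat g(k)|\,e^{\ell(k)},\qquad\qquad[g]=\sum_{j>J}\kappa^j\,|\hat g(z^j)| .
$$
The coefficients may be scalars, vectors in $V\otimes\CC$ with the Hermitian norm, or multilinear maps of $V\otimes\CC$ with the operator norm. The product $\langle\cdot,\cdot\rangle$ is extended bilinearly. A series of finite norm is an analytic function on $\TT^d$, and $\|gh\|\le\|g\|\|h\|$. By Lemma~\ref{lem:shift}, $[g]$ is finite whenever $\|g\|$ is. Lemma~\ref{lem:excess} gives
\begin{equation}\label{eq:product}
[gh]\le CM\|g\|\|h\|+|\hat h(0)|\,[g]\qquad\text{if }\ \hat g(0)=0 .
\end{equation}
We denote by $\nabla$ the derivative along $V$, so that $\nabla e_k\cdot y=i\langle\xi(k),y\rangle e_k$, and we put $\|g\|_1=\|g\|+\|\nabla g\|$. The derivative along $\omega$ is $\partial_\omega e_k=i\delta(k)e_k$.

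Two more operators on $V$-valued functions are needed in order to keep track of the volume. In Case I we simply set $\LL={\rm Id}$ and $B=0$. In Case II let $\LL$ be the Leray projection onto divergence free fields: it keeps $\hat g(0)$ and projects $\hat g(k)$, $k\ne0$, orthogonally to the line spanned by $\xi(k)^\perp$. It does not increase $\|\cdot\|$, $[\,\cdot\,]$ or the $L^2$ norm. Using the coordinates of $V$, put
$$
B(u,\tilde u)=-({\rm Id}-\LL)\big(u^1\partial_2\tilde u^2,\,-u^1\partial_1\tilde u^2\big).
$$
Then $\LL B=0$ and $\dv B(u,\tilde u)=-(\partial_1u^1\partial_2\tilde u^2-\partial_2u^1\partial_1\tilde u^2)$. The $k$-th coefficient of $B$ is a multiple of $\xi(k)$, so the $k$-th coefficients of $\nabla B$ and $\dv B$ have the same norm. If $u,\tilde u$ are odd functions, then so is $B(u,\tilde u)$. Odd functions and derivatives have zero mean, so \eqref{eq:product} applies, and for odd $u,\tilde u$ we get
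\begin{equation}\label{eq:B}
\|B(u,\tilde u)\|_1\le C\|u\|_1\|\tilde u\|_1,\qquad[B(u,\tilde u)]+[\nabla B(u,\tilde u)]\le CM\|u\|_1\|\tilde u\|_1 .
\end{equation}

\section{Self-similar vector fields: the fixed point equation}\label{sec:equation}

We look for a vector field $X=\omega+v$ and a diffeomorphism $U={\rm id}+u$, with $v$ and $u$ taking values in $V$, such that $U^*X=\mu A^*X$. In this section we encode both unknowns in a single function $w$.

Let $\cE$ be the complex Banach space of even functions $w\colon\TT^d\to V\otimes\CC$ with $\|w\|<\infty$ and $\LL w=w$. For $w\in\cE$ define
$$
r=\sum_{k\in\cR}\hat w(k)e_k,\qquad u^\circ=\sum_{k\notin\cR}\frac{\hat w(k)}{i\delta(k)}\,e_k,\qquad v=Tw=\mu^{-1}\sum_{k\in\cR}A\hat w(k)\,e_{z^{-1}k} .
$$
Thus $w=r+\partial_\omega u^\circ$ and $v=\mu^{-1}A\,r\circ A^{-1}$. By \eqref{eq:n} and Lemma~\ref{lem:shift}, $T$ maps $\cE$ to itself and $\|T\|\le\kappa$. By Lemma~\ref{lem:res}, $\|u^\circ\|_1\le Cd^2\|w\|$.

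Assume that $\|w\|<d^{-3}$. By \eqref{eq:B} and the contraction principle, the equation
$$
u=u^\circ+B(u,u)
$$
has a unique odd solution with $\|u\|_1\le2\|u^\circ\|_1\le C/d$, and it depends holomorphically on $w$. Since $\nabla u$ has zero mean, \eqref{eq:ell} gives
\begin{equation}\label{eq:sup}
\sup_{\TT^d}|\nabla u|\le e^{-6d/35}.
\end{equation}
Finally, let
\begin{equation}\label{eq:N}
N(w)=\LL\Big(\sum_{n\ge1}\frac1{n!}\nabla^nv\,(u,\dots,u)-\nabla u\cdot r\Big).
\end{equation}
All these operations take real functions to real functions.

\begin{lemma}\label{lem:N}
The map $N$ is holomorphic from the ball $\{\|w\|<d^{-3}\}$ of $\cE$ to $\cE$, and
$$
\|N(w)\|\le Cd^2\|w\|^2,\qquad[N(w)]\le M .
$$
\end{lemma}

\begin{proof}
For $k\in\cR$ we have $|\xi(z^{-1}k)|\le10|k|_*$. So Lemma~\ref{lem:shift} gives
$$
\|\nabla^nv\|\le\kappa\|w\|\,\sup_{x\ge0}\,(10x)^ne^{-0.99x}\le8\cdot11^n\,n!\,\|w\| .
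$$
Hence the series in \eqref{eq:N} converges uniformly on the ball. Its sum has the form $G\cdot u$, where $G$ is a matrix function with $\|G\|\le C\|w\|$. All the terms of \eqref{eq:N} are even, and the first bound follows from $\|u\|_1\le Cd^2\|w\|$.

The function $u^\circ$ has no resonant frequencies, so $[u^\circ]=[\nabla u^\circ]=0$. Hence $[u]+[\nabla u]\le CM\|u\|_1^2$ by \eqref{eq:B}. Since $u$ and $\nabla u$ have zero mean, \eqref{eq:product} yields $[N(w)]\le CM\|w\|\le M$.
\end{proof}

\begin{proposition}\label{prop:anosov}
Let $w\in\cE$ be a real function with $\|w\|<d^{-3}$ such that
\begin{equation}\label{eq:fixed}
w=Tw+N(w).
\end{equation}
Then $U={\rm id}+u$ is a diffeomorphism, and $f=A\circ U^{-1}$ is a real-analytic Anosov diffeomorphism which fixes $0$. It satisfies the first item of Theorem~\ref{thm:main} with $X=\omega+v$. In Case II it preserves Lebesgue measure.
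\end{proposition}

\begin{proof}
The differential $DU$ acts as ${\rm Id}+\nabla u$ on $V$ and as the identity on $\RR^d/V$. By \eqref{eq:sup}, $U$ is a local diffeomorphism. It is homotopic to the identity, so it is an analytic diffeomorphism. It fixes $0$ because $u$ is odd. In Case II we have $\dv u=\dv B(u,u)=-\det\nabla u$, and therefore $\det DU=1+\dv u+\det\nabla u=1$.

Let $Y=\omega+r=\mu A^{-1}X\circ A$.

\begin{claim}\label{clm:conj}
$DU\cdot Y=X\circ U$.
\end{claim}

\begin{proof}[Proof of the Claim]
The difference of the two sides is the $V$-valued function
$$
E=r+\partial_\omega u+\nabla u\cdot r-v\circ U .
$$
Expanding $e_k\circ U=e_k\exp(i\langle\xi(k),u\rangle)$, we see that the absolutely convergent series in \eqref{eq:N} sums to $v\circ U-v$. Also $\LL(r+\partial_\omega u)=w$ and $\LL v=Tw$. So \eqref{eq:fixed} says that $\LL E=0$, which settles Case I.

In Case II consider the $V$-valued field $E'=(DU)^{-1}E=Y-U^*X$. It is divergence free, because $X$ and $Y$ are divergence free and $U$ preserves volume. Hence $0=\LL E=E'+\LL(\nabla u\cdot E')$. Taking $L^2$ norms and using \eqref{eq:sup}, we obtain $E'=0$.
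\end{proof}

By the claim, $Df\cdot X=AY\circ U^{-1}=\mu X\circ f$. The field $X$ is transverse to $L^u$, since $V\subset L^u$. So it spans a uniformly contracted invariant line field which is complementary to $L^u$.

The differential $Df$ preserves $V$ and $L^u$, and it acts as $A$ on $L^u/V$. Its conorm on $V$ is at least $\rho/(1+e^{-6d/35})>1$. Thus $Df^{-1}|_{L^u}$ is a bounded block triangular cocycle whose diagonal blocks both contract exponentially. Hence it contracts exponentially, and $L^u$ is the unstable subbundle.
\end{proof}

\section{The leading resonance}\label{sec:resonance}

In this section we reduce \eqref{eq:fixed} to a finite system for the principal Fourier coefficients, and we find the leading term of this system.

\subsection{Reduction to the principal frequencies}

Let $\Pi$ be the projection of $\cE$ onto the principal frequencies. Its image consists of the functions
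$$
p(s)=\sum_{J<j<d}s_j\kappa^{-j}n_j\,(e_{z^j}+e_{-z^j}),\qquad s=(s_j)_{J<j<d}\in\CC^{d-J-1}.
$$
Let $\cD$ be the polydisk given by $|s_j|<R_j$, where
$$
R_j=d^{-5}(\kappa/e)^je^{-d/5}.
$$
The radii $R_j$ increase with $j$. By \eqref{eq:ell}, $\|p(s)\|\le4d^{-4}$ on $\cD$.

\begin{lemma}\label{lem:LS}
There is a holomorphic map $w\colon\cD\to\cE$, real for real $s$, such that $w(0)=0$, $\|w(s)\|\le Cd^{-4}$ and
$$
\Pi w=p(s),\qquad({\rm Id}-\Pi)\big(w-Tw-N(w)\big)=0 .
$$
\end{lemma}

\begin{proof}
Let $T'$ be the restriction of $({\rm Id}-\Pi)T$ to $\ker\Pi$. It preserves the constants and the functions of zero mean. On the former it is $\kappa$ times an isometry. On the latter it has norm at most $0.98$, by Lemma~\ref{lem:shift}. Hence $\|({\rm Id}-T')^{-1}\|\le50$. With $w=p+w'$ the equation becomes
\begin{equation}\label{eq:LS}
w'=({\rm Id}-T')^{-1}({\rm Id}-\Pi)\big(Tp+N(p+w')\big).
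\end{equation}
By Lemma~\ref{lem:N} and the Cauchy estimate, $N$ has Lipschitz constant $O(1/d)$ on the ball of radius $d^{-3}/2$. So the right side of \eqref{eq:LS} is a contraction of the ball $\|w'\|\le2000\,d^{-4}$ in $\ker\Pi$. Its iterates starting from $0$ are holomorphic in $s$, are real for real $s$, and converge uniformly.
\end{proof}

From now on $w,r,v,u$ and $N=N(w)$ are regarded as functions of $s\in\cD$. The coefficient of an element of $\cE$ at $z^l$ is a multiple of $n_l$. So we can define holomorphic functions $\sigma_l$ and $\Phi_j$ on $\cD$ by
$$
\hat N(z^l)=\sigma_l\,\kappa^{-l}n_l\quad(l>J),\qquad\qquad\Phi_j=\sum_{l\ge j}\sigma_l\quad(J<j<d).
$$
They are real for real $s$. By Lemma~\ref{lem:N},
\begin{equation}\label{eq:sigma}
|\Phi_j|\le\sum_{l>J}|\sigma_l|\le M,\qquad\qquad\sum_{l>J}|\sigma_l|\,\kappa^{-l}e^{\ell(z^l)}\le1 .
\end{equation}

\begin{lemma}\label{lem:reduced}
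If $s_j=\Phi_j(s)$ for all $J<j<d$, then $w(s)$ solves \eqref{eq:fixed}.
\end{lemma}

\begin{proof}
Define $s_l$ also for $l\ge d$ by $\hat w(z^l)=s_l\kappa^{-l}n_l$. By \eqref{eq:n}, the component of \eqref{eq:fixed} at $\pm z^l$, $l>J$, reads $s_l=s_{l+1}+\sigma_l$. For $l\ge d$ it holds by Lemma~\ref{lem:LS}. Since $[w]<\infty$, we have $s_l\to0$, and so $s_d=\sum_{l\ge d}\sigma_l$. The hypothesis now gives the components with $J<l<d$. These are the only ones not covered by Lemma~\ref{lem:LS}.
\end{proof}

\subsection{Terms of degree at most eight}

Write $w=\sum_{\alpha\neq0}w_\alpha s^\alpha$ for the Taylor series at $s=0$, and similarly for $r,v,u$ and $N$. The series of $N$ starts in degree two. We have $({\rm Id}-\Pi)Tp=2s_{J+1}\kappa^{-J}n_J\cos x_J$, and $T$ annihilates this function because $z^J\notin\cR$. So, by \eqref{eq:LS}, the linear terms are
\begin{equation}\label{eq:linear}
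\begin{aligned}
w^{(1)}&=p+2s_{J+1}\kappa^{-J}n_J\cos x_J,&\qquad r^{(1)}&=p,\\
u^{(1)}&=2s_{J+1}\rho^{-J}n_J\sin x_J,&\qquad v^{(1)}&=\sum_{J\le j<d-1}2s_{j+1}\kappa^{-j}n_j\cos x_j .
\end{aligned}
\end{equation}
Let $j(\alpha)$ be the largest index with $\alpha_j\ne0$. A frequency $k$ occurring in a Taylor coefficient of index $\alpha$ is called \emph{admissible} if $|k|\le|\alpha|$ and $k_j=0$ for all $j\notin[J,j(\alpha)]$. It is called \emph{extremal} if, moreover, $|k|=|\alpha|$.

\begin{lemma}\label{lem:selection}
All frequencies of $w_\alpha,r_\alpha,v_\alpha,u_\alpha$ with $|\alpha|\le7$, and of $N_\alpha$ with $|\alpha|\le8$, are admissible. In these ranges every extremal frequency of $u_\alpha$ or $N_\alpha$ has $k_J\ne0$. For $2\le|\alpha|\le7$, the functions $r_\alpha$ and $v_\alpha$ have no extremal frequencies, and $w_\alpha$ has the same extremal coefficients as $N_\alpha$.
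\end{lemma}

\begin{proof}
We use induction on $|\alpha|$, starting from \eqref{eq:linear}. Let $2\le|\alpha|\le8$. By \eqref{eq:N}, a frequency $k$ of $N_\alpha$ is a sum of one frequency of some $v_\beta$ or $r_\beta$ and at least one frequency of some $u_{\beta'}$, where all the multi-indices involved add up to $\alpha$. Hence $k$ is admissible. If $k$ is extremal, then all summands are extremal and there is no cancellation in any coordinate. The summands coming from $u$ then give $k_J\neq0$. The same reasoning applies to $B(u,u)_\alpha$, and it gives $|k_J|\ge2$ for its extremal frequencies.

Now let $|\alpha|\le7$. By \eqref{eq:LS}, $w_\alpha=({\rm Id}-T')^{-1}({\rm Id}-\Pi)N_\alpha$, and on functions of zero mean the inverse is given by the Neumann series. By the last item of Lemma~\ref{lem:res}, a resonant admissible frequency has $k_J=0$. So $T$ shifts its coordinates down by one place, which preserves admissibility and $|k|$. The extremal frequencies of $N_\alpha$ are non-resonant, so they are annihilated by $T$ and by $\Pi$. This proves the assertions about $w_\alpha$. The assertions about $r_\alpha$, $v_\alpha=Tw_\alpha$ and $u_\alpha=u^\circ_\alpha+B(u,u)_\alpha$ follow.
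\end{proof}

\begin{proposition}\label{prop:Q}
The terms of degree at most $8$ of the functions $\sigma_l$ have the following properties.
\begin{enumerate}
\item For $J<l<d$, every such monomial $s^\alpha$ in $\sigma_l$ has $|\alpha|\ge2$ and $j(\alpha)\ge l$.
\item For $d\le l\le2d-2$ and $l\ne d+J$ there are no such terms.
\item For $l=d+J$ they form a homogeneous polynomial $Q(s_{J+1},s_{J+2})$ of degree $8$, whose coefficients are $O(7^d)$. Moreover,
$$
Q(t,t)=c\,t^8,\qquad\text{where}\quad\frac{7^d}{Cd}\le c\le C\,7^d .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The first item follows from admissibility of $z^l$. If $d\le l\le2d-2$, then $z^l=7z^{l-d+1}-z^{l-d}$ has $|z^l|=8$. So it can only occur in degree $8$, as an extremal frequency. The lowest non-zero coordinate of an extremal frequency of $N_\alpha$ has index $J$, which gives $l=d+J$.

To compute $Q$, put $\eta=\xi(z^{J+1})$, and for $0\le q\le7$ put
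$$
k^{(q)}=qz^{J+1}-z^J,\qquad\delta_q=\delta(k^{(q)})=\mu^J(q\mu-1),\qquad\xi_q=\xi(k^{(q)}) .
$$
Then $k^{(7)}=z^{d+J}$. For $q\le6$ let $y_q$ be the part of degree $q+1$ of $\hat w(k^{(q)})$. Let $y_7=Q\,\kappa^{-d-J}n_{d+J}$ be the part of degree $8$ of $\hat N(k^{(7)})$. By \eqref{eq:linear}, $y_0=s_{J+1}\kappa^{-J}n_J$.

The $J$-th coordinate of $k^{(q)}$ is $-1$. Hence $B(u,u)$ does not contribute to the extremal coefficient of $u$ at $k^{(q)}$, $q\le6$, and this coefficient is $y_q/(i\delta_q)$. For the same reason, a term of \eqref{eq:N} which contributes to $y_{q+1}$ contains exactly one factor $u$. By Lemma~\ref{lem:selection}, the other factor comes from $v^{(1)}$ or $r^{(1)}$, and its frequency has to be $z^{J+1}$. Therefore, for $0\le q\le6$,
\begin{equation}\label{eq:recursion}
y_{q+1}=\frac{\kappa^{-J-1}}{\delta_q}\,\LL\Big(s_{J+2}\langle\eta,y_q\rangle\,n_{J+1}-s_{J+1}\langle\xi_q,n_{J+1}\rangle\,y_q\Big),
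\end{equation}
where $\LL$ acts as it does at the frequency $k^{(q+1)}$. Here $|\eta|,|\xi_q|\le C\rho^J$ and $|\delta_q|\ge\mu^J/8$, so this recursion has bounded coefficients. It follows that $Q$ depends only on $s_{J+1},s_{J+2}$ and has coefficients $O(\kappa^d)$. Now set $s_{J+1}=s_{J+2}=t$.

\medskip
\noindent{\bf Case I.} The recursion becomes $y_{q+1}=\dfrac t\kappa\cdot\dfrac{(q-1)\nu-1}{1-q\mu}\,y_q$. Hence
$$
c=\kappa^{d-7}\,\frac{(\nu+1)(\nu-1)(2\nu-1)(3\nu-1)(4\nu-1)(5\nu-1)}{\prod_{q=0}^6(1-q\mu)} .
$$
The bounds on $c$ follow because $\nu-1>1/d$.

\medskip
\noindent{\bf Case II.} Write $y_q=h_q\xi_q^\perp$, so that $h_0=-t\kappa^{-J}\rho^{-J}$. We have $n_{J+1}=\rho^{-J-1}\eta^\perp$ and $\eta+\xi_q=\xi_{q+1}$. By \eqref{eq:n},
$$
\langle\eta,\xi_q^\perp\rangle=-\langle\xi_q,\eta^\perp\rangle=-\gamma\rho^{2J}.
$$
So the vector in parentheses in \eqref{eq:recursion} equals $-t\gamma\rho^{J-1}h_q\,\xi_{q+1}^\perp$, and $h_{q+1}=\dfrac{t\gamma}{\kappa\rho(1-q\mu)}\,h_q$. Since $\xi_7^\perp=\rho^{d+J}n_{d+J}$, we obtain
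$$
c=\frac{(\kappa\rho)^{d-7}(-\gamma)^7}{\prod_{q=0}^6(1-q\mu)} .
$$
The bounds on $c$ follow because $1/2<-\gamma<2$.
\end{proof}

\subsection{The remainder}

Let $\eps=c^{-1/7}$ be the positive root of $t=ct^8$. Then
\begin{equation}\label{eq:eps}
C^{-1}\le7^d\eps^7\le Cd,\qquad\text{and so}\qquad e^{-0.278\,d}\le\eps\le e^{-0.2779\,d},
\end{equation}
because $\frac17\log7=0.27798\ldots$. Put $\theta=3d^5e^{d/5}\eps$, which is at most $e^{-0.07d}$. If $|s_j|\le3\eps$, then $|s_j|\le\theta R_j$.

\begin{proposition}\label{prop:remainder}
If $|s_l|\le3\eps$ for all $J<l<d$, then
$$
\big|\Phi_j(s)-Q(s_{J+1},s_{J+2})\big|\le\eps\,e^{-d/50},\qquad J<j<d .
$$
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Q}, the Taylor series of $\Phi_j-Q$ consists of three groups of terms. We show that each of them is $o(\eps e^{-d/50})$.

\emph{Terms of degree at least $9$.} By \eqref{eq:sigma}, the function $\lambda\mapsto\Phi_j(\lambda s)$ is bounded by $M$ on the disk $|\lambda|<1/\theta$. By the Cauchy estimates and \eqref{eq:eps}, these terms add up to at most
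$$
2M\theta^9\le Cd^{45}\,(7^d\eps^7)\,e^{9d/35}\eps^2\le Cd^{46}e^{-0.0207\,d}\,\eps .
$$
Here we used $9/5-54/35=9/35<0.2572$.

\emph{Terms of degree at most $8$ of $\sigma_l$ with $l<d$.} By \eqref{eq:sigma} and \eqref{eq:ell}, $|\sigma_l|\le d^5R_l$ on $\cD$. By the Cauchy estimates, the term of $\sigma_l$ with multi-index $\alpha$ is at most $d^5R_l\prod_m(|s_m|/R_m)^{\alpha_m}$. The product has at least two factors, and one of them has $m\ge l$, hence $R_m\ge R_l$. So this term is at most $3d^5\eps\theta$. There are at most $d^9$ pairs $(l,\alpha)$, and the total is at most $3d^{14}e^{-0.07d}\eps$.

\emph{Terms of degree at most $8$ of $\sum_{l\ge2d-1}\sigma_l$.} We have $\ell(z^{2d-2})\ge8a_{d-2}\ge8d$ and $\kappa<e^2$. By \eqref{eq:sigma} and Lemma~\ref{lem:shift}, this sum is bounded on $\cD$ by $\kappa^{2d-2}e^{-\ell(z^{2d-2})}\le e^{-4d}$. The same bound holds for each of its homogeneous parts, and this is enough by \eqref{eq:eps}.
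\end{proof}

\section{The nonlinear solution: proof of Theorem \ref{thm:main}}

We will use the Poincar\'e--Miranda theorem. It states that a continuous map from a box in $\RR^n$ to $\RR^n$ has a zero, provided that for every $j$ its $j$-th component is negative on one of the two faces orthogonal to the $j$-th axis and positive on the other.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use the real coordinates $t=s_{J+1}$ and $\tau_j=s_j-t$, $J+1<j<d$, and consider the box
$$
\eps/2\le t\le2\eps,\qquad|\tau_j|\le3\eps e^{-d/50}.
$$
Proposition~\ref{prop:remainder} applies on this box. It gives $|\Phi_j-\Phi_{J+1}|\le2\eps e^{-d/50}$. So the function $\tau_j-(\Phi_j-\Phi_{J+1})$ has the sign of $\tau_j$ on the two faces where $|\tau_j|$ is maximal. By Proposition~\ref{prop:Q} and \eqref{eq:eps},
$$
|Q(t,t+\tau_{J+2})-ct^8|\le C\,7^d\eps^7|\tau_{J+2}|=o(\eps).
$$
Hence $\Phi_{J+1}-t=\eps(t/\eps)^8-t+o(\eps)$. This is negative for $t=\eps/2$ and positive for $t=2\eps$. By the Poincar\'e--Miranda theorem these functions have a common zero $s$, at which $s_j=\Phi_j(s)$ for all $j$.

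By Lemma~\ref{lem:reduced}, $w(s)$ is a real solution of \eqref{eq:fixed}. Proposition~\ref{prop:anosov} provides an analytic Anosov diffeomorphism $f$ which satisfies the first item of the theorem, and also property (II) in Case II.

Next we compute $Df(0)$. By \eqref{eq:sup}, the matrix $\nabla u(0)$ is a holomorphic function on $\cD$ bounded by $e^{-6d/35}$. At our point $s$, its terms of degree at least two add up to at most
$$
2e^{-6d/35}\theta^2\le Cd^{10}e^{8d/35}\eps^2=o(\eps).
$$
So by \eqref{eq:linear}, up to an operator of norm $o(\eps)$,
$$
\nabla u(0)\colon\ y\mapsto2t\rho^{-J}\langle\xi(z^J),y\rangle\,n_J .
$$
Recall that $Df(0)$ acts as $A({\rm Id}+\nabla u(0))^{-1}$ on $V$ and as $A$ on $\RR^d/V$. Using \eqref{eq:n} we find
$$
\tr Df(0)-\tr A=-2t\rho^{-J}\langle\xi(z^J),An_J\rangle+o(\eps)=-2\gamma t+o(\eps)\ne0 .
$$

Suppose that $f$ is $C^1$ conjugate to an affine automorphism of an infranilmanifold. This manifold has fundamental group $\ZZ^d$, so it is a flat torus. The linear part of the automorphism is then conjugate to the action of $f$ on the fundamental group, which is $A$. Hence $Df(0)$ is conjugate to $A$, a contradiction. This proves the second item.

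Finally, in Case I we have $|\det Df(0)|=(1+2t+o(\eps))^{-1}<1$. A bi-Lipschitz conjugacy to a volume preserving diffeomorphism would give an $f$-invariant measure whose density is bounded away from $0$ and $\infty$. Then $|\det Df^n|$ would have a positive lower bound independent of $n$ almost everywhere, and by continuity everywhere. This fails at the origin, which proves property (I).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:action}]
We have $F=A+\varphi$, where $\varphi=-Au\circ U^{-1}$ is periodic and takes values in $V$. The map
$$
H={\rm id}+\sum_{n\ge0}A^{-n-1}\varphi\circ F^n
$$
is the unique solution of $H\circ F=A\circ H$ at bounded distance from the identity. By the Franks--Manning theorem~\cite{Fr,Mn}, for an Anosov diffeomorphism of a torus this solution is the lift of a homeomorphism $h$ of $\TT^d$.

Let $\phi^t$ be the flow of $X$ on $\RR^d$, so that $F\circ\phi^t=\phi^{\mu t}\circ F$. The vector $H(\phi^tx)-H(x)-t\omega$ lies in $V$. Its image under $A^n$ is $H(\phi^{\mu^nt}F^nx)-H(F^nx)-\mu^nt\omega$, which tends to zero as $n\to\infty$. Since $A$ expands $V$, we conclude that
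\begin{equation}\label{eq:flow}
H\circ\phi^t=H+t\omega .
\end{equation}

For $n\in\ZZ^d$ let $t_n\omega$ be the stable component of $2\pi n$. Then $(0,n)$ acts on $L^u$ by $x\mapsto\phi^{-t_n}(x+2\pi n)$, and $(1,0)$ acts by $F$. These maps are analytic. By \eqref{eq:flow}, the restriction of $H$ to $L^u$ conjugates the action to the affine one. There is no $C^1$ conjugacy, because the derivatives of $F|_{L^u}$ and $A|_{L^u}$ at their unique fixed points have different traces.

For the second item take $t=2\pi\beta$, where $\beta$ is a real algebraic number outside $\QQ(\mu)$. The numbers $1,\beta,\beta\mu,\dots,\beta\mu^{d-1}$ are algebraic and linearly independent over $\QQ$. So the translation by $t\omega$ is minimal, and it is Diophantine by Liouville's inequality. By \eqref{eq:flow}, $h$ conjugates the time-$t$ map of $X$ to this translation. A homeomorphism commuting with a minimal translation is itself a translation, so every other conjugacy differs from $h$ by a translation. By Theorem~\ref{thm:main}, $h$ is not a $C^1$ diffeomorphism.
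\end{proof}

\end{document}
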